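\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand\co{\operatorname{co}}
\newcommand\F{\mathcal F}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}

\title{Noetherian crossed products and amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the groups $G$ for which there exists a non-zero noetherian strongly $G$-graded ring: they are exactly the amenable groups, and the ring can then be taken to be a hereditary noetherian domain that is a crossed product over a division ring. The existence part follows from a theorem on Hopf-Galois extensions, which also applies to infinite-dimensional Lie algebras.
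\end{abstract}

\maketitle

\section{introduction}

Let $G$ be a group. A ring $R=\bigoplus_{g\in G}R_g$ is strongly $G$-graded if $R_gR_h=R_{gh}$ for all $g,h\in G$. The main examples are the crossed products $D*G$, where $R_1=D$ and each $R_g$ contains a unit, and among them the group rings. If $G$ is polycyclic-by-finite and $D$ is noetherian, then every crossed product $D*G$ is noetherian, by an argument going back to Hall \cite{hall}, see \cite{pas}. An old question, usually attributed to Baer, asks whether any other group can have a noetherian group ring. The corresponding problem for crossed products is to determine the groups $G$ for which some $D*G$, or more generally some non-zero strongly $G$-graded ring, is noetherian. This class is larger than that of polycyclic-by-finite groups: an infinite Kummer extension of fields is a crossed product over an infinite abelian torsion group.

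A general obstruction was found by Kropholler and Lorensen \cite{kl}, who extended work of Bartholdi and Kielak \cite{bar} on group algebras. It follows from their theorem that if $R$ is noetherian and strongly $G$-graded, and $R_1$ is a domain, then $G$ is amenable. As far as we know, it was not known which amenable groups occur. We show that all of them do, and we remove the assumption on $R_1$, so that the problem has the following answer.

\begin{theorem}\label{main}
Let $G$ be a group and let $k$ be a field. The following assertions are equivalent.
\begin{enumerate}
\item $G$ is amenable.
\item There exist a division $k$-algebra $D$ and a crossed product $k$-algebra $D*G$ that is a hereditary noetherian domain.
\item There exists a non-zero right noetherian strongly $G$-graded ring.
\end{enumerate}
\end{theorem}

There is no finiteness or countability assumption on $G$. This is in contrast with group algebras, since $kG$ can only be noetherian if all the subgroups of $G$ are finitely generated. The theorem applies, for example, to all solvable groups and to all groups of intermediate growth, so the noetherian property cannot be expected to come from the Hilbert basis theorem.

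We obtain the implication (1) $\Rightarrow$ (2) by viewing crossed products as cleft Hopf-Galois extensions. It is a special case of the next result, where amenability refers to the linear F{\o}lner condition recalled in Subsection \ref{subam}.

\begin{theorem}\label{hopf}
Let $H$ be a Hopf algebra with bijective antipode over a field $k$, such that $E\otimes H$ is stably finite for every division $k$-algebra $E$. There exists a cleft $H$-Galois extension $D\subset A$ such that $D$ is a division algebra, $A$ is a hereditary domain, and $A$ is noetherian if and only if $H$ is amenable.
\end{theorem}

The algebra $A$ is built from a free $H$-comodule algebra by inverting every matrix whose inversion is compatible with the coaction. It is hereditary because it is a localization of a free algebra. The Galois map transports the F{\o}lner condition from $H$ to $A$, where it yields the Ore condition, and a hereditary Ore domain is noetherian.

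Theorem \ref{hopf} also provides a noetherian crossed product over the enveloping algebra of the Witt algebra (Corollary \ref{lie}), although this enveloping algebra is not noetherian, by a theorem of Sierra and Walton \cite{sw}.

Several earlier constructions are close to ours. Generic crossed products for finite groups are classical, see e.g. \cite{sni}, and generic Hopf-Galois extensions with a central base were introduced by Aljadeff and Kassel \cite{ak}. Crossed products of a free field by a quotient of a free group occur in the work of Linnell \cite{lin}. McConnell and Pettit \cite{mp} discovered that a generic twisted group algebra of $\mathbb Z^n$ is hereditary. Our tools on free algebras are those of Cohn \cite{cohn}, Bergman and Dicks \cite{bd} and Schofield \cite{sch}, and the dimension count leading to the Ore condition is Tamari's \cite{tam}.

Section 2 gathers the known facts that we need on cleft extensions, amenability and localization. The extension of Theorem \ref{hopf} is constructed and studied in Section 3. Section 4 contains the proof of Theorem \ref{main} and the application to Lie algebras.

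\section{Preliminaries}

\subsection{Notation and conventions}
We work over an arbitrary field $k$. Rings are associative and unital, and the words noetherian and hereditary refer to both sides unless a side is specified. A ring is stably finite if $PQ=I$ implies $QP=I$ for square matrices $P,Q$ over it. This property passes to subrings. Our reference for Hopf algebras is \cite{mon}. The antipode $S$ is always assumed to be bijective, and a right coaction is written $\rho(a)=a_{(0)}\otimes a_{(1)}$.

\subsection{Cleft extensions}\label{subcleft}
Let $H$ be a Hopf algebra, let $A$ be a right $H$-comodule algebra and let
$$D=A^{\co H}=\{a\in A:\ \rho(a)=a\otimes 1\}.$$
The extension $D\subset A$ is cleft if there is a convolution invertible colinear map $H\to A$. We will use the following standard facts.

$\bullet$ The extension is cleft if and only if $A$ is a crossed product $D\#_\sigma H$ with an invertible cocycle (\cite{mon}, Theorem 7.2.2). For $H=kG$ these are the crossed products $D*G$.

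$\bullet$ A cleft extension is Galois (\cite{mon}, Theorem 8.2.4). Since $S$ is bijective, both maps
\begin{align*}
\kappa : A\otimes_D A&\longrightarrow A\otimes H, & a\otimes b&\longmapsto (a\otimes 1)\rho(b),\\
\kappa' : A\otimes_D A&\longrightarrow A\otimes H, & a\otimes b&\longmapsto \rho(a)(b\otimes 1)
\end{align*}
are then bijective (\cite{mon}, Section 8.1).

\subsection{Amenability and the Ore condition}\label{subam}
We say that $H$ is amenable if, for every finite-dimensional subspace $V\subset H$ containing $1$ and every $\delta>0$, there is a non-zero finite-dimensional subspace $W\subset H$ with
$$\dim WV\leq (1+\delta)\dim W,$$
see \cite{elek,bar0}. The group algebra of an amenable group is amenable: take for $W$ the span of a F{\o}lner set. So is a Hopf algebra whose finitely generated subalgebras have subexponential growth: take for $W$ a suitable power of $V$.

\begin{lemma}\label{tamari}
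Let $H$ be an amenable Hopf algebra, let $E$ be a division algebra and let $R=E\otimes H$. There is no injective morphism $R^2\to R$ of left $R$-modules, or of right $R$-modules.
\end{lemma}

\begin{proof}
A morphism of left modules has the form $(u_1,u_2)\mapsto u_1z_1+u_2z_2$. Choose a finite-dimensional $V\ni 1$ with $z_1,z_2\in E\otimes V$, and then $W$ with $\dim WV<2\dim W$. The morphism restricts to a left $E$-linear map $(E\otimes W)^2\to E\otimes WV$, which cannot be injective. The case of right modules is symmetric, because $VS^{-1}(W)=S^{-1}(WS(V))$ shows that the F{\o}lner condition also holds on the other side.
\end{proof}

Recall that a domain $A$ is left Ore if $Aa\cap Ab\neq 0$ for all non-zero $a,b\in A$. The next lemma is classical, and has an obvious right-handed version.

\begin{lemma}\label{ore}
A left hereditary left Ore domain is left noetherian.
\end{lemma}

\begin{proof}
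Let $I$ be a left ideal and let $0\neq x\in I$. Let $f:I\to A$ be a module map with $f(x)=0$. For $y\in I$ we can write $ay=bx$ with $a\neq 0$, so $af(y)=0$. Hence $f=0$.

Since $I$ is projective, there are elements $y_i\in I$ and module maps $f_i:I\to A$ such that, for each $y\in I$, almost all $f_i(y)$ vanish and $y=\sum_i f_i(y)y_i$. Taking $y=x$, we see that almost all the maps $f_i$ are zero. Thus $I$ is finitely generated.
\end{proof}

\subsection{Subalgebras of the free field}\label{subfree}
Let $T=k\langle X\rangle$ be the free algebra on an arbitrary set $X$. The inner rank of an $m\times n$ matrix over $T$ is the least $s$ for which it is a product of an $m\times s$ and an $s\times n$ matrix over $T$. An $n\times n$ matrix is full if its inner rank is $n$. We rely on the following theorem of Cohn (\cite{cohn}, Sections 2.5 and 7.5).

\begin{theorem}\label{cohn}
The algebra $T$ embeds in a division algebra $\F$, the free field, in such a way that the rank over $\F$ of any matrix over $T$ equals its inner rank. In particular, a square matrix over $T$ is invertible over $\F$ if and only if it is full.
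\end{theorem}

A set $\Sigma$ of square matrices over $T$ will be called closed if
\begin{enumerate}
\item it contains the $1\times 1$ matrix $1$;
\item it contains every block matrix $\left(\begin{smallmatrix}P&M\\0&Q\end{smallmatrix}\right)$ with $P,Q\in\Sigma$;
\item it contains $P_1$ and $P_2$ whenever these are square matrices over $T$ with $P_1P_2\in\Sigma$.
\end{enumerate}

\begin{lemma}\label{closed}
Let $f:T\to B$ be an algebra map, with $B$ stably finite. The set of square matrices $P$ such that $f(P)$ is invertible over $B$ is closed.
\end{lemma}

\begin{proof}
Conditions (1) and (2) are clear. If $f(P_1)f(P_2)$ is invertible, each factor has a one-sided inverse, and so is invertible.
\end{proof}

In particular the full matrices form a closed set. For a set $\Sigma$ of square matrices, let $T_\Sigma$ be the universal localization: the algebra obtained from $T$ by adjoining the entries of an inverse for each matrix in $\Sigma$. An algebra map defined on $T$ extends to $T_\Sigma$ if and only if it makes these matrices invertible, and the extension is then unique. The next lemma is known, see \cite{bd,sch}. We include a proof, in which the argument for heredity is that of Cuntz and Quillen \cite{cq}.

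\begin{lemma}\label{loc}
Let $\Sigma$ be a closed set of full matrices. The natural map $T_\Sigma\to\F$ is injective, and $T_\Sigma$ is hereditary.
\end{lemma}

\begin{proof}
Consider the elements of $T_\Sigma$ of the form $uP^{-1}v$, where $P\in\Sigma$, $u$ is a row over $T$ and $v$ is a column over $T$. They include the elements of $T$ and the entries of the matrices $P^{-1}$. They are stable under sums, by means of block diagonal matrices, and under products, since
$$(uP^{-1}v)(u'P'^{-1}v')=\begin{pmatrix}u&0\end{pmatrix}\begin{pmatrix}P&-vu'\\0&P'\end{pmatrix}^{-1}\begin{pmatrix}0\\v'\end{pmatrix}.$$
Hence every element of $T_\Sigma$ has this form. To $b=uP^{-1}v$ we associate the matrix
\begin{equation}\label{border}
Q=\begin{pmatrix}P&v\\u&0\end{pmatrix}
\end{equation}
over $T$. By row and column operations, over any $T$-algebra where $P$ is invertible, $Q$ is invertible if and only if $uP^{-1}v$ is.

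Suppose that $b$ maps to $0$ in $\F$. Then $Q$ is not full, so
$$Q=\begin{pmatrix}P_1\\u_1\end{pmatrix}\begin{pmatrix}P_2&v_2\end{pmatrix}$$
over $T$, with $P_1,P_2$ square of the same size as $P$. As $P_1P_2=P$, both $P_1$ and $P_2$ belong to $\Sigma$. In $T_\Sigma$ we get
$$b=u_1P_2(P_1P_2)^{-1}P_1v_2=u_1v_2=0,$$
which proves the first assertion.

Now let $\pi:B\to T_\Sigma$ be a surjective algebra map whose kernel has square zero. Lifting the elements of $X$ gives an algebra map $T\to B$. It makes the matrices in $\Sigma$ invertible, since they are invertible modulo a nilpotent ideal. It therefore extends to $T_\Sigma$, and the extension is a section of $\pi$ by uniqueness. Thus the second Hochschild cohomology group of $T_\Sigma$ vanishes for every bimodule. It follows that
$$\Ext^2_{T_\Sigma}(M,N)\simeq {\rm H}^2(T_\Sigma,\Hom_k(M,N))=0$$
for all left modules $M,N$, and likewise for right modules.
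\end{proof}

If $\Sigma$ is any set of full matrices, the smallest closed set $\overline\Sigma$ containing it consists of full matrices. We identify $T_{\overline\Sigma}$ with its image in $\F$ and denote it by $T(\Sigma)$. If $\Sigma\subset\Sigma'$, then $T(\Sigma)\subset T(\Sigma')$.

We also need the following rank criterion for linear matrices, due to Cohn and to Fortin and Reutenauer \cite{fr}.

\begin{lemma}\label{shrunk}
Let $x_1,\ldots,x_t$ be linearly independent elements of the span of $X$, and let $L_1,\ldots,L_t$ be $m\times n$ matrices over $k$. Suppose that $L=\sum_ix_iL_i$ has rank less than $m$ over $\F$. Then there is a subspace $U\subset k^m$ of row vectors with $\dim\sum_iUL_i<\dim U$.
\end{lemma}

\begin{proof}
Write $L=PQ$ over $T$, with $P$ of size $m\times s$ and $s<m$. Denoting homogeneous components by subscripts, we have $P_0Q_0=0$ and $L=P_0Q_1+P_1Q_0$. Let $U=\{u\in k^m:\ uP_0=0\}$. For $u\in U$ we have $uL=uP_1Q_0$, so each $uL_i$ lies in the row space of $Q_0$. This space has dimension
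$$\rk Q_0\leq s-\rk P_0<m-\rk P_0=\dim U,$$
as required.
\end{proof}

\section{The generic cleft extension}

In this section $H$ satisfies the assumptions of Theorem \ref{hopf}. Let $T$ be the tensor algebra of the direct sum of countably many copies of $H$, and let $\gamma_n:H\to T$, $n\geq 1$, be the inclusions of these copies. Then $T$ is a free algebra, and a right $H$-comodule algebra for
$$\rho(\gamma_n(h))=\gamma_n(h_{(1)})\otimes h_{(2)}.$$
We keep the notation of Subsection \ref{subfree}.

We call a set $\Sigma$ of full matrices over $T$ \emph{stable} if $\rho(P)$ is invertible over $T(\Sigma)\otimes H$ for every $P\in\Sigma$. A union of stable sets is stable, so there is a largest stable set $\Sigma_H$. The algebra $T(\Sigma_H)\otimes H$ is contained in $\F\otimes H$, and hence is stably finite. Lemma \ref{closed}, applied to $\rho:T\to T(\Sigma_H)\otimes H$, shows that $\overline{\Sigma_H}$ is stable. Thus $\Sigma_H$ is closed. We put
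$$A=T(\Sigma_H)=T_{\Sigma_H}\subset\F.$$
By Lemma \ref{loc}, $A$ is a hereditary domain. The map $\rho$ extends to an algebra map $\rho:A\to A\otimes H$. This extension is coassociative and counital, because algebra maps defined on $A$ are determined by their restrictions to $T$. So $A$ is a right $H$-comodule algebra, and we put $D=A^{\co H}$.

\begin{lemma}\label{division}
The algebra $D$ is a division algebra.
\end{lemma}

\begin{proof}
Let $0\neq b\in D$. Write $b=uP^{-1}v$ with $P\in\Sigma_H$, and let $Q$ be the matrix \eqref{border}. It is full, since $b$ is invertible in $\F$. Let $\Sigma'=\Sigma_H\cup\{Q\}$ and $A'=T(\Sigma')\supset A$. Both $P$ and $Q$ are invertible over $A'$, so $b$ is invertible in $A'$. Over $A'\otimes H$ the matrix $\rho(P)$ is invertible, and so is the element
$$\rho(u)\rho(P)^{-1}\rho(v)=\rho(b)=b\otimes 1.$$
Hence $\rho(Q)$ is invertible over $A'\otimes H$, and $\Sigma'$ is stable. By maximality $\Sigma'=\Sigma_H$, so $b$ is invertible in $A$. Its inverse is coinvariant since $\rho$ is an algebra map.
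\end{proof}

\begin{lemma}\label{cleft}
The extension $D\subset A$ is cleft.
\end{lemma}

\begin{proof}
We show that the colinear map $\gamma=\gamma_1:H\to A$ is convolution invertible. Let $C\subset H$ be a non-zero finite-dimensional subcoalgebra with basis $c_1,\ldots,c_r$, and write $\Delta(c_j)=\sum_ic_i\otimes c_{ij}$. Then
$$\Delta(c_{ij})=\sum_lc_{il}\otimes c_{lj},\qquad \varepsilon(c_{ij})=\delta_{ij},$$
and the matrix $c=(c_{ij})$ is invertible over $H$, with inverse $(S(c_{ij}))$.

Consider the matrix $P=(\gamma(c_{ij}))$ over $T$. The algebra map $T\to k$ given by $\gamma_n(h)\mapsto\varepsilon(h)$ sends $P$ to the identity matrix, so $P$ is full. Moreover $\rho(P)$ is the matrix product $(P\otimes 1)(1\otimes c)$. Hence $\{P\}$ is stable, and $P$ is invertible over $A$.

For $f\in\Hom(C,A)$ we have $(f*\gamma)(c_j)=\sum_if(c_i)\gamma(c_{ij})$. So right multiplication by $\gamma_{|C}$ in the convolution algebra $\Hom(C,A)\simeq A^r$ is right multiplication by $P$, and is bijective. Thus $\gamma_{|C}$ is invertible. By uniqueness, the inverses obtained for the various $C$ are compatible. Since $H$ is the directed union of its finite-dimensional subcoalgebras, they define an inverse of $\gamma$.
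\end{proof}

\begin{lemma}\label{noeth}
If $H$ is amenable, then $A$ is noetherian.
\end{lemma}

\begin{proof}
By Lemma \ref{ore}, it is enough to show that $A$ is left and right Ore. Suppose that $a_1,a_2\in A$ are non-zero and $Aa_1\cap Aa_2=0$. Then
$$\mu:A^2\longrightarrow A,\qquad (u_1,u_2)\longmapsto u_1a_1+u_2a_2$$
is injective and left $D$-linear. Since $D$ is a division algebra, ${\rm id}_\F\otimes_D\mu$ is injective as well.

By Lemma \ref{cleft}, the left $A$-linear map $\kappa$ of Subsection \ref{subcleft} is bijective. Applying $\F\otimes_A-$, we get a bijection
$$\F\otimes_DA\longrightarrow \F\otimes H,\qquad f\otimes a\longmapsto (f\otimes 1)\rho(a).$$
It transforms right multiplication by $a_i$ into right multiplication by $\rho(a_i)$. Therefore
$$(\F\otimes H)^2\longrightarrow\F\otimes H,\qquad (z_1,z_2)\longmapsto z_1\rho(a_1)+z_2\rho(a_2)$$
is injective, which contradicts Lemma \ref{tamari}. So $A$ is left Ore.

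The right Ore condition follows in the same way from the bijection $A\otimes_D\F\to\F\otimes H$, $a\otimes f\mapsto\rho(a)(f\otimes 1)$, induced by $\kappa'$.
\end{proof}

\begin{lemma}\label{converse}
If $H$ is not amenable, then $A$ is not left noetherian.
\end{lemma}

\begin{proof}
There are $\delta>0$ and a finite-dimensional $V\subset H$ with $\dim WV\geq(1+\delta)\dim W$ for every finite-dimensional $W\subset H$. Let $C$ be a finite-dimensional subcoalgebra containing a sufficiently high power of $V$. Then
\begin{equation}\label{expand}
\dim WC\geq 2\dim W
\end{equation}
for every such $W$. Let $c_1,\ldots,c_r$ be a basis of $C$ and write $\Delta(c_l)=\sum_jd_{lj}\otimes c_j$, so that $\varepsilon(d_{lj})=\delta_{lj}$. For $i=1,2$ and $1\leq j\leq r$, put
$$a_i=\sum_{l=1}^r\gamma_{(i-1)r+l}(c_l),\qquad x_{ij}=\sum_{l=1}^r\gamma_{(i-1)r+l}(d_{lj}).$$
We have $\rho(a_i)=\sum_jx_{ij}\otimes c_j$. The $2r$ elements $x_{ij}$ are linearly independent, as one sees by applying the counits of the first $2r$ copies of $H$.

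We claim that $a_1,a_2$ are left linearly independent over $A$. Suppose that $u_1a_1+u_2a_2=0$ with $(u_1,u_2)\neq(0,0)$. Choose a finite-dimensional $W\subset H$ with $\rho(u_1),\rho(u_2)\in\F\otimes W$, and consider the linear maps
$$L_{ij}:W^2\longrightarrow WC,\qquad (w_1,w_2)\longmapsto w_ic_j,$$
written as matrices acting on row vectors. The relation $\rho(u_1)\rho(a_1)+\rho(u_2)\rho(a_2)=0$ says that the non-zero row $(\rho(u_1),\rho(u_2))\in\F\otimes W^2$ is annihilated by $\sum_{i,j}x_{ij}L_{ij}$. By Lemma \ref{shrunk}, there is a subspace $U\subset W^2$ with $\dim\sum_{i,j}UL_{ij}<\dim U$. Let $W'\subset W$ be the sum of the two projections of $U$. Then $\sum_{i,j}UL_{ij}=W'C$ and $U\subset W'\oplus W'$. Hence $\dim W'C<2\dim W'$, contradicting \eqref{expand}.

The claim shows that the sum of non-zero left ideals $\sum_{n\geq 0}Aa_1a_2^n$ is direct, so $A$ is not left noetherian.
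\end{proof}

Lemmas \ref{division} to \ref{converse} together prove Theorem \ref{hopf}.

\section{Application to groups and Lie algebras}

We use two results from the literature. The first is a special case of the main theorem of Ara, O'Meara and Perera \cite{aop}.

\begin{theorem}\label{sf}
If $G$ is an amenable group and $E$ is a division ring, the group ring $EG$ is stably finite.
\end{theorem}

A ring $R$ satisfies the strong rank condition if there is no injective module map $R^{n+1}\to R^n$ for any $n$. We consider right modules here; the two sides are exchanged by passing to the opposite ring. A non-zero right noetherian ring satisfies this condition. The second result is the theorem of Kropholler and Lorensen \cite{kl}.

\begin{theorem}\label{klthm}
Let $R$ be a strongly $G$-graded ring such that $R_1$ is a domain. Then $R$ satisfies the strong rank condition if and only if $R_1$ does and $G$ is amenable.
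\end{theorem}

To remove the assumption on $R_1$ we make the following reduction. The facts on Goldie's theorem and Ore localization used in the proof can be found in \cite{mr}, Chapter 2.

\begin{lemma}\label{reduce}
Suppose that there is a non-zero right noetherian strongly $G$-graded ring. Then there exist a subgroup $G_0\subset G$ of finite index and a right noetherian strongly $G_0$-graded ring whose neutral component is a division ring.
\end{lemma}

\begin{proof}
Let $R$ be the given ring. After dividing by a maximal proper graded ideal, we may assume that $R$ has no non-zero proper graded ideal. The ring $B=R_1$ is right noetherian, since $IR\cap B=I$ for each right ideal $I$ of $B$. Let $N$ be its largest nilpotent ideal. For $g\in G$ the ideal $R_gNR_{g^{-1}}$ of $B$ is nilpotent, so
$$R_gN=R_gNR_{g^{-1}}R_g\subset NR_g.$$
Hence $NR$ is a proper graded ideal of $R$, and $N=0$. By Goldie's theorem, the set $\mathcal C$ of regular elements of $B$ is a right Ore set in $B$, it meets every essential right ideal of $B$, and $B\mathcal C^{-1}$ is semisimple artinian.

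We check that $\mathcal C$ is a right Ore set of regular elements in $R$. Let $c\in\mathcal C$ and $x\in R_g$. If $cx=0$, then $c$ annihilates $xR_{g^{-1}}\subset B$, so $xR_{g^{-1}}=0$ and $x=0$. Similarly $xc=0$ implies $x=0$. Next, $1\in R_gR_{g^{-1}}$ shows that $R_g$ is a finitely generated right $B$-module, so it has finite uniform dimension. Its submodule $cR_g\simeq R_g$ is therefore essential. It follows that, for any $x\in R$, the right ideal $\{b\in B:\ xb\in cR\}$ is a finite intersection of essential right ideals of $B$, and so meets $\mathcal C$. This is the Ore condition.

The localization $Q=R\mathcal C^{-1}$ is right noetherian. It is strongly $G$-graded, with $Q_g=R_g\mathcal C^{-1}$, and $Q_1$ is semisimple artinian. The equivalences $M\mapsto M\otimes_{Q_1}Q_g$ define an action of $G$ on the finite set of isomorphism classes of simple right $Q_1$-modules. Let $e\in Q_1$ be a primitive idempotent and let $G_0$ be the stabilizer of the class of $eQ_1$. It has finite index in $G$.

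The ring $eQe$ is right noetherian, and $eQ_1e$ is a division ring. Since $eQ_ge\simeq\Hom_{Q_1}(eQ_1,eQ_g)$ and $eQ_g\simeq eQ_1\otimes_{Q_1}Q_g$, we have $eQ_ge\neq 0$ exactly when $g\in G_0$. Finally let $0\neq x\in eQ_ge$. Then $xQ_{g^{-1}}$ is a non-zero submodule of the simple module $eQ_1$, so $xy=e$ for some $y\in Q_{g^{-1}}$, and $x(eye)=e$. Thus $eQe$ is strongly $G_0$-graded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). The Hopf algebra $H=kG$ is amenable, and $E\otimes H=EG$ is stably finite for every division algebra $E$, by Theorem \ref{sf}. Theorem \ref{hopf} gives a cleft extension $D\subset A$, with $D$ a division algebra and $A$ a hereditary noetherian domain. Such an extension is a crossed product $D*G$, so (2) holds.

The implication (2) $\Rightarrow$ (3) is clear.

Assume (3). The ring provided by Lemma \ref{reduce} satisfies the strong rank condition, so $G_0$ is amenable by Theorem \ref{klthm}. Since $G_0$ has finite index, $G$ is amenable.
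\end{proof}

\begin{remark}
{\rm Theorem \ref{main} does not answer Baer's question, which concerns the trivial action and the trivial cocycle. It does show that an argument for that question which remains valid for crossed products over division rings cannot yield more than amenability. We do not know whether the division algebra in assertion (2) can always be chosen commutative.}
\end{remark}

We end with the case of enveloping algebras.

\begin{corollary}\label{lie}
Let $\mathfrak g$ be a Lie algebra over $k$ such that $U(\mathfrak g)$ is amenable, for instance one whose finitely generated subalgebras have subexponential growth. There exist a division algebra $D$ and a crossed product $D\#_\sigma U(\mathfrak g)$ that is a hereditary noetherian domain.
\end{corollary}

\begin{proof}
The enveloping algebra of a finitely generated Lie algebra of subexponential growth has subexponential growth \cite{smi}, so the growth condition does imply that $U(\mathfrak g)$ is amenable. Let $E$ be a division algebra. By the Poincar\'e-Birkhoff-Witt theorem, $E\otimes U(\mathfrak g)$ has a filtration whose associated graded ring is a polynomial ring over $E$, so it is a domain. By Lemma \ref{tamari} it is an Ore domain. It therefore embeds in a division ring, and is stably finite. Theorem \ref{hopf} now applies.
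\end{proof}

In particular the corollary applies to the Witt algebra, to the Virasoro algebra and to the affine Kac-Moody algebras, all of which have polynomial growth.

\end{document}
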